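\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Bu}{\boldsymbol{u}}
\newcommand{\Bb}{\boldsymbol{b}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title[Prandtl--Batchelor flows in a driven cavity]{Prandtl--Batchelor flows in a circular cavity whose wall is partly at rest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the steady Navier--Stokes system in a disk, driven by an arbitrary smooth nonnegative tangential wall velocity. We construct solutions which converge, as the viscosity tends to zero, to the rigid rotation predicted by Batchelor and Wood. There is no smallness assumption, and the wall may be at rest outside an arbitrarily short arc. The first step is to show that the periodic Prandtl layer, whose equation degenerates on the resting wall, is smooth and does not separate. The second step is an estimate for the linearized Navier--Stokes system which is uniform in the viscosity. In both steps, the convection term controls an energy weighted by the velocity, and a weighted interpolation inequality compensates for the vanishing of the weight at the wall.
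\end{abstract}

\maketitle

\section{Introduction and Main Results}

A classical problem on flows at high Reynolds number is to describe the steady eddy which a moving wall drives in a closed cavity. Let $D$ be the unit disk, let $(r,s)$ be polar coordinates with $s\in\T=\mathbb{R}/2\pi\mathbb{Z}$, and let $x^\perp=(-x_2,x_1)$. Consider
\begin{equation}\label{NS}
\left\{
\begin{aligned}
&\Bu\cdot\nabla\Bu+\nabla p=\nu\Delta\Bu,\quad \dv\Bu=0 &&\text{in } D,\\
&\Bu=f(s)\,x^\perp &&\text{on }\partial D.
\end{aligned}
\right.
\end{equation}
Prandtl \cite{Prandtl} and Batchelor \cite{Batchelor} argued that the vorticity becomes constant, as $\nu\to0$, in a region of nested closed streamlines. A single eddy in $D$ should therefore tend to a rigid rotation $a x^\perp$. By requiring the boundary layer to be periodic, Batchelor \cite{Batchelor} and Wood \cite{Wood} (see also \cite{FL}) found the value
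\begin{equation}\label{BW}
a=\Big(\frac1{2\pi}\int_\T f^2\,ds\Big)^{1/2}.
\end{equation}
The model case of this theory is the driven cavity, in which one part of the wall moves and the other part is at rest \cite{Batchelor,Squire,Burggraf}. The problem is to prove that \eqref{NS} has solutions with the predicted limit.

The rigorous results in the literature are perturbative. For $f$ close to a positive constant, Kim \cite{Kim} constructed the periodic boundary layer, and Fei, Gao, Lin and Tao \cite{FGLT} constructed solutions of \eqref{NS} converging to $ax^\perp$; see also \cite{DM}. This theory has been extended to annuli \cite{FGLT2,PZZ} and to periodic channels \cite{FPZ,JT}. In \cite{FPZ} one wall is at rest, but the limiting flow vanishes there too, so that this wall carries no layer of order one. Drivas, Iyer and Nguyen \cite{DIN} constructed small periodic Prandtl layers in noncircular domains. For selection principles which take the convergence as a hypothesis, we refer to \cite{GXX}.

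On a wall at rest, steady Prandtl expansions were justified by Guo and Iyer \cite{GI}, Gao and Zhang \cite{GZ}, and Iyer and Masmoudi \cite{IM}. These works concern flows with prescribed inflow data, and need a short interval, a concave profile, or a profile close to that of Blasius. G\'erard-Varet and Maekawa \cite{GM} treated forced shear layers with a short period. None of these conditions is available in a cavity. To our knowledge, the prediction \eqref{BW} had not been justified for any nonzero $f$ which vanishes somewhere.

Throughout the paper we assume only that
\begin{equation}\label{hyp}
f\in C^\infty(\T),\qquad f\ge0,\qquad f\not\equiv0.
\end{equation}
Put $\e=\sqrt\nu$, $n=(1-r^2)/2$ and $Y=n/\e$. The stream function $\Psi(s,Y)$ of the boundary layer should solve the Prandtl problem
\begin{equation}\label{Pr}
P(\Psi):=\Psi_Y\Psi_{sY}-\Psi_s\Psi_{YY}-\Psi_{YYY}=0,\qquad \Psi(s,0)=0,\quad \Psi_Y(s,0)=f.
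\end{equation}
Let $\cS$ be the Fr\'echet space of smooth functions on $\T\times[0,\infty)$ which, with all their derivatives, decay faster than any power. Let $\cX\simeq\mathbb{R}\times\cS$ be the space of functions $\Phi$ such that $\Phi(s,0)=0$ and $\Phi_Y-\alpha\in\cS$ for some constant $\alpha$. Our first result concerns the layer.

\begin{theorem}\label{thm1}
Assume \eqref{hyp}. The problem \eqref{Pr} has a unique solution $\Psi\in\cX$ such that $U=\Psi_Y$ is positive for $0<Y\le\infty$. It satisfies $U-a\in\cS$, with $a$ given by \eqref{BW}, and
\begin{equation}\label{Ubound}
c\,\big(f(s)+\min\{Y,1\}\big)\le U(s,Y)\le C\big(f(s)+\min\{Y,1\}\big),
\end{equation}
where the positive constants $c$ and $C$ depend only on $f$.
\end{theorem}

\begin{remark}
By \eqref{Ubound}, the wall shear $U_Y(s,0)$ is at least $c$ wherever $f(s)=0$. The layer is smooth also at the points where the wall stops or starts, with no condition on the zero set of $f$ or on the order of vanishing. For the regularity of layers on a wall which is entirely at rest, see \cite{GI2,WZ}.
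\end{remark}

The main result is that this layer is realized by Navier--Stokes flows.

\begin{theorem}\label{thm2}
Assume \eqref{hyp}. There are $\nu_0>0$ and $C$, depending only on $f$, such that for $0<\nu<\nu_0$ the problem \eqref{NS} has a smooth solution $\Bu^\nu$ with
\begin{equation}\label{main}
\sup_D\Big|\Bu^\nu-U\Big(s,\frac{1-r^2}{2\sqrt\nu}\Big)x^\perp\Big|\le C\sqrt\nu .
\end{equation}
In particular, $\|\Bu^\nu-ax^\perp\|_{L^2(D)}\le C\nu^{1/4}$. Furthermore:
\begin{enumerate}
\item $\Bu^\nu$ has exactly one stagnation point in the open disk, and all other streamlines there are closed curves around it;
\item there are constants $a_\nu=a+O(\sqrt\nu)$ such that $\curl\Bu^\nu=2a_\nu+O(\nu^j)$ on compact subsets of $D$, for every $j$;
\item $\sqrt\nu\,\curl\Bu^\nu=-U_Y(s,0)+O(\sqrt\nu)$ on $\partial D$.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus a moving arc of any length can drive a single eddy which fills the cavity. The proof also gives an expansion of $\Bu^\nu$ to all orders, and its local uniqueness. We do not claim global uniqueness, and we do not treat wall velocities which change sign or are discontinuous.
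\end{remark}

The idea of the proof comes from the work of Wang and Xie \cite{WX} on Hagen--Poiseuille flow. After a Fourier transform along the flow, they observed that the imaginary part of the energy identity is an energy weighted by the base velocity, which has a sign at every Reynolds number. The weight vanishes on the wall. They recover the loss from inequalities of Hardy type and from weighted interpolation with the viscous energy (see also \cite{GHM}). Our base flow is not parallel, but its dependence on $s$ produces only terms of lower order, so that the mechanism survives at high tangential frequencies. We use it twice. In Lemma \ref{reg} it gives the smoothness of the degenerate layer. In Section \ref{sec-uniform} it reduces the linearized Navier--Stokes problem to a number of frequencies independent of $\nu$. These frequencies are governed by the linearized Prandtl equation, which has no kernel by Kato's inequality.

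Division of the stream function by the base velocity, and the resulting positivity of the viscous term, are due to \cite{GI,GZ}. The von Mises and Crocco transformations and the use of barriers are classical \cite{OS}. The scheme of a high order approximation followed by a linear estimate is that of \cite{FGLT}, and a compactness argument is also used in \cite{JT}.

Sections \ref{sec-apriori} and \ref{sec-reg} contain the proof of Theorem \ref{thm1}. The linearized Prandtl problem is solved in Section \ref{sec-lin}, and approximate solutions of \eqref{NS} are built in Section \ref{sec-app}. Section \ref{sec-uniform} gives the uniform linear estimate, from which Theorem \ref{thm2} is deduced in Section \ref{sec-nonlin}. Three elementary lemmas are proved in the appendix.

\section{Von Mises formulation and a priori estimates}\label{sec-apriori}

For uniformly parabolic equations, with $s$ as time, we use the maximum principle, local boundedness of solutions, and the Krylov--Safonov and Schauder estimates \cite{Lieberman}. We also use the Fredholm alternative for periodic Dirichlet problems \cite{Hess}.

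Suppose that $\Psi(s,0)=0$ and $U=\Psi_Y>0$ for $Y>0$. Take $\eta=\Psi$ as a variable and put $Q(s,\eta)=U^2$. Derivatives in $s$ of functions of $(s,\eta)$ are taken at fixed $\eta$. Then
\begin{equation}\label{vm}
U_Y=\tfrac12Q_\eta,\qquad U_{YY}=\tfrac12\sqrt Q\,Q_{\eta\eta},\qquad P(\Psi)=\tfrac12\big(Q_s-\sqrt Q\,Q_{\eta\eta}\big).
\end{equation}
For $0<\delta\le1$ let $f_\delta=f+\delta$, and let $a_\delta$ be given by \eqref{BW} with $f_\delta$ in place of $f$. We study
\begin{equation}\label{pme}
2(\sqrt Q)_s=Q_{\eta\eta}\quad\text{in }\T\times(0,\infty),\qquad Q(s,0)=f_\delta^2 .
\end{equation}
In Sections \ref{sec-apriori}--\ref{sec-lin}, the constants $c$ and $C$ do not depend on $\delta$. A family of functions is called \emph{uniformly smooth} if each derivative is bounded independently of $\delta$. Put $M=1+\max f$, $\mu=\max|f'|$, and $\Gamma=\{f=0\}\times\{0\}$.

\begin{lemma}\label{exist}
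The problem \eqref{pme} has a smooth solution with $\delta^2\le Q\le M^2$ and $Q-a_\delta^2\in\cS$.
\end{lemma}

\begin{proof}
Given a H\"older continuous $A$ with $\delta\le A\le M$, solve $Q_s=AQ_{\eta\eta}$ on $\T\times(0,R)$, with the values $f_\delta^2$ at $\eta=0$ and $a_\delta^2$ at $\eta=R$. Then $\delta^2\le Q\le M^2$, and $Q$ has a H\"older bound independent of $A$. By Schauder's fixed point theorem, the map $A\mapsto\sqrt Q$ has a fixed point. It is smooth, with bounds independent of $R\ge1$. Integration of \eqref{pme} over $\T$ shows that the mean of $Q(\cdot,\eta)$ is affine in $\eta$, hence equal to $a_\delta^2$. Let $R\to\infty$ and apply Lemma \ref{decay}.
\end{proof}

\begin{lemma}\label{barrier}
There are $c_1,\eta_2>0$, independent of $\delta$, such that
\begin{gather}
c\,(f_\delta^2+\min\{\eta,1\})\le Q\le C(f_\delta^2+\min\{\eta,1\}),\label{Qbound}\\
c_1-f_\delta^2/\eta_2\le Q_\eta(s,0)\le C.\label{shear}
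\end{gather}
\end{lemma}

\begin{proof}
Choose an interval $[s_0,s_1]$, of length $l$, and $k>0$ such that $f\ge k^2l$ on it. The functions $\sqrt Q$ and $v=k^2(s-s_0)-k\eta$ both solve $w_s=\sqrt Q\,w_{\eta\eta}+w_\eta^2$. Moreover, $v\le\sqrt Q$ on the parabolic boundary of $[s_0,s_1]\times[0,kl]$. Hence $Q(s_1,\eta)\ge c$ for $\eta\le\eta_1:=kl/2$.

Since $\sqrt Q\le M$, the function $c\,e^{-M(\pi/\eta_1)^2(s-s_1)}\sin(\pi\eta/\eta_1)$ is a subsolution of $\partial_s-\sqrt Q\,\partial_\eta^2$ on $[s_1,s_1+2\pi]\times[0,\eta_1]$. Thus $Q\ge c\eta$ for all $s$ and $\eta\le\eta_1/2$. Lemma \ref{decay}(i), applied on $\eta\ge\eta_1/2$, gives
\begin{equation}\label{low}
Q\ge 2c_1\min\{\eta,1\}\quad\text{for some } c_1>0.
\end{equation}

Fix $\eta_2\in(0,1]$ with $\mu\eta_2\le c_1$, and put
\begin{align*}
Q^+&=f_\delta^2+(M^2+\mu)\eta-\mu\eta^2&&(0\le\eta\le1),\\
Q^-&=f_\delta^2(1-\eta/\eta_2)+c_1\eta+\mu\eta^2&&(0\le\eta\le\eta_2).
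\end{align*}
Then $|2(\sqrt{Q^\pm})_s|\le2\mu$ and $Q^\pm_{\eta\eta}=\mp2\mu$. So $Q^+$ is a supersolution and $Q^-$ is a subsolution of \eqref{pme}. Both equal $Q$ at $\eta=0$, while $Q^+\ge Q$ at $\eta=1$ and $Q^-\le Q$ at $\eta=\eta_2$. Lemma \ref{kato}, with $\gamma=2/(\sqrt Q+\sqrt{Q^\pm})$, gives $Q\le Q^+$ and $Q\ge Q^-$ on the respective strips. Together with \eqref{low}, this proves \eqref{Qbound} and \eqref{shear}.
\end{proof}

By \eqref{Qbound}, the equation is uniformly parabolic outside any neighborhood of $\Gamma$. Therefore $Q$ is uniformly smooth there. By Lemma \ref{decay}, the decay of $Q-a_\delta^2$ and its derivatives is uniform in $\delta$.

\begin{lemma}\label{C2}
One has $|Q_\eta|+|Q_s|\le C$. Equivalently, $|U_Y|+|U_{YY}|\le C$.
\end{lemma}

\begin{proof}
The function $w=Q_\eta$ solves $w_s=(\sqrt Q\,w_\eta)_\eta$ and vanishes at infinity. Hence $|Q_\eta|\le C$ by \eqref{shear} and the maximum principle.

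The symmetries of \eqref{pme} provide three bounded solutions of the linearized equation $(z/\sqrt Q)_s=z_{\eta\eta}$, namely $Q_s$, $Q_\eta$ and $4Q-\eta Q_\eta$. For the last one, both sides equal $2Q_{\eta\eta}-\eta Q_{\eta\eta\eta}$. By \eqref{shear}, the solution
\[
z_0=Q_\eta+\frac{4Q-\eta Q_\eta}{4\eta_2}
\]
is at least $c_1$ on the wall. It is bounded above uniformly in $\delta$. Since $|Q_s(s,0)|\le2M\mu$, Lemma \ref{kato} applied to $\pm Q_s-2M\mu z_0/c_1$ gives $|Q_s|\le C$.
\end{proof}

\section{Regularity of the boundary layer}\label{sec-reg}

Let $\Psi$ be the layer with wall velocity $f_\delta$, defined by $Y=\int_0^{\Psi}Q^{-1/2}d\eta$. It remains to estimate $\Psi$ near $\Gamma$, where we use Crocco's variables.

By \eqref{shear} and Lemma \ref{C2}, there is $y_0\in(0,1]$ with the following property. If $\delta\le y_0$ and $f(s)\le y_0$, then $U_Y\ge c$ from the wall up to the height at which $y=U-f_\delta$ reaches $y_0$. On
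\[
\cO=\{(s,y):\ f(s)<y_0,\ 0\le y<y_0\}
\]
define $m(s,y)=1/U_Y$. Then $c\le m\le C$ and $|m_y|\le C$. Also $m=2/Q_\eta$ and $y=\sqrt Q-f_\delta$, with $\partial_\eta y\ge c$ and $y^2\le C\eta$. Hence $m$ is uniformly smooth on compact subsets of $\cO\setminus\Gamma$.

For later use, we derive the equation for $m$ without assuming that $P=P(\Psi)$ vanishes. Write $U_Y=w(s,U)$. The identities
\[
(U\partial_s-\Psi_s\partial_Y)U=ww_U+P,\qquad (U\partial_s-\Psi_s\partial_Y)U_Y=U_{YYY}+P_Y
\]
give $Uw_s-w^2w_{UU}=w^2(P/w)_U$. On the wall, $ww_U+P=f_\delta f'$. In terms of $m$ and $y$, these relations read
\begin{equation}\label{crocco}
\left\{
\begin{aligned}
&(f_\delta+y)(m_s-f'm_y)-\partial_y^2(-1/m)=-\partial_y(mP),\\
&\partial_y(-1/m)+f_\delta f'm=mP\quad\text{at } y=0.
\end{aligned}
\right.
\end{equation}

In the next lemma, $\|\cdot\|$ is the norm of $L^2(ds\,dy)$.

\begin{lemma}\label{reg}
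Let $z$ be smooth on $\T\times[0,\infty)$, vanish for $y\ge1$, and solve
\begin{equation}\label{model}
(f_\delta+y)(z_s-f'z_y)-J_y=F_1,\qquad (J+f_\delta f'z)|_{y=0}=F_2,
\end{equation}
where $F_1$ and $F_2$ are uniformly smooth. Suppose that either
\begin{enumerate}
\item[(i)] $J=Az_y$ with $A=(1+z)^{-2}$, $c\le1+z\le C$ and $|z_y|\le C$; or
\item[(ii)] $J=(Az)_y$ with $A\ge c$ uniformly smooth, and $\|z\|+\|z_y\|\le C$.
\end{enumerate}
Then $z$ is uniformly smooth.
\end{lemma}

\begin{proof}
Write $z_k=\partial_s^kz$ and $J_k=\partial_s^kJ$. We prove by induction that $\|z_k\|+\|\partial_yz_k\|+\|J_k\|\le C_k$. This holds for $k=0$. Let $k\ge1$, and assume it for smaller indices. For every $\theta>0$ one has
\begin{equation}\label{comm}
\|J_k-A\partial_yz_k\|\le\theta\|\partial_yz_k\|+C_\theta(1+\|z_k\|).
\end{equation}
In case (ii) this follows from Leibniz's rule. In case (i) we use the inequalities of Gagliardo--Nirenberg and Moser in the variable $s$,
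\[
\|\partial_s^jv\|_{L^{2k/j}}\le C\|v\|_{L^\infty}^{1-j/k}\|\partial_s^kv\|^{j/k},\qquad \|\partial_s^kA\|\le C\|z_k\|.
\]
They give $\|\partial_s^jA\,\partial_yz_{k-j}\|\le C\|z_k\|^{j/k}\|\partial_yz_k\|^{1-j/k}$ for $1\le j\le k$, which implies \eqref{comm}.

Differentiating \eqref{model} $k$ times gives
\[
(f_\delta+y)(\partial_sz_k-f'\partial_yz_k)+kf'z_k-\partial_yJ_k=O(1),\qquad (J_k+f_\delta f'z_k)|_{y=0}=O(1),
\]
where the terms $O(1)$ are bounded in $L^2$. Multiply by $z_k$ and integrate. By periodicity, the term with $\partial_sz_k$ contributes $-\frac12\iint f'z_k^2$. Using \eqref{comm} and $\int_\T z_k(s,0)^2ds\le2\|z_k\|\|\partial_yz_k\|$, we obtain
\begin{equation}\label{re}
\|\partial_yz_k\|\le C(1+\|z_k\|).
\end{equation}
The equation of order $k-1$ reads $(f_\delta+y)z_k=\partial_yJ_{k-1}+O(1)$, with $J_{k-1}|_{y=0}=O(1)$. Multiplying it by $z_k$ and using $f_\delta\ge0$, we get
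\begin{equation}\label{im}
\iint y\,z_k^2\le C(\|z_k\|+\|\partial_yz_k\|)\le C(1+\|z_k\|).
\end{equation}
Now \eqref{re}, \eqref{im} and the interpolation inequality \eqref{w1} yield $\|z_k\|^2\le C(1+\|z_k\|)^{4/3}$. With \eqref{re} and \eqref{comm}, this closes the induction.

Thus $z$ is bounded in $H^k_sH^1_y$ for all $k$. Suppose that it is bounded in $H^k_sH^j_y$ for all $k$, where $j\ge1$. By \eqref{model} the same is true of $J$, and hence of $z_y$. Induction on $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\zeta_0\in C_c^\infty(\cO)$ with $0\le\zeta_0\le1$ and $\zeta_0=1$ near $\Gamma$. Put $z=\zeta_0(m-1)$, and define $F_1,F_2$ by \eqref{model} with $J$ as in case (i). Near $\Gamma$, \eqref{crocco} gives $F_1=0$ and $F_2=-f_\delta f'$. Away from $\Gamma$, $z$ is already uniformly smooth. So Lemma \ref{reg} applies, and $m$ is uniformly smooth near $\Gamma$.

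Since $Y=\int_0^ym\,dy'$, the function $U=f_\delta+y$ is uniformly smooth in $(s,Y)$ near $\Gamma$. Near the other points of the wall this follows from $Y=\int_0^\eta Q^{-1/2}d\eta'$. Hence $U$ is uniformly smooth in a strip $0\le Y\le Y_1$.

By \eqref{Qbound}, $\partial_Y(f_\delta^2+\Psi)^{1/2}$ lies between two positive constants while $\Psi\le1$. This gives \eqref{Ubound} with $f_\delta$ in place of $f$. In particular $\Psi(s,Y_1)\ge c$. The formula $Y=Y_1+\int_{\Psi(s,Y_1)}^{\Psi}Q^{-1/2}d\eta$ then shows that all derivatives of $\Psi$ of positive order are uniformly bounded for $Y\ge Y_1$. Therefore $U-a_\delta=\sqrt{Q(s,\Psi)}-a_\delta$ is bounded in $\cS$. Bounded sets of $\cS$ are relatively compact, so a subsequence converges as $\delta\to0$ to the required solution.

If two solutions are given, their functions $Q_1,Q_2$ are bounded and agree on the wall. Lemma \ref{kato} gives $Q_1=Q_2$, and $Q$ determines $\Psi$.
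\end{proof}

\section{Analysis on the linearized Prandtl problem}\label{sec-lin}

The linearization of $P$ at a solution $\Psi$ is
\[
\ell\Phi=U\Phi_{sY}+U_s\Phi_Y-U_Y\Phi_s-\Psi_s\Phi_{YY}-\Phi_{YYY}.
\]
It maps $\cX$ into $\cS$. The variation of $Q$ at fixed $\eta$ is $2h$, where
\begin{equation}\label{h}
h=U\Phi_Y-U_Y\Phi=U^2(\Phi/U)_Y
\end{equation}
is regarded as a function of $(s,\eta)$. Linearizing \eqref{vm} gives, for $Y>0$,
\begin{equation}\label{linvm}
\ell\Phi=\sqrt Q\,\big[(h/\sqrt Q)_s-h_{\eta\eta}\big].
\end{equation}
This is an identity between differential operators with smooth coefficients, so it also holds for distributions.

\begin{pro}\label{solve}
Let $\Psi$ be the layer of Theorem \ref{thm1}. For $F\in\cS$ and $k\in C^\infty(\T)$, there is $\Phi\in\cX$ with $\ell\Phi=F$ and $\Phi_Y(s,0)=k$.
\end{pro}

\begin{proof}
After subtracting $kYe^{-Y}$, we may assume that $k=0$. It suffices to solve the problem for the layers with wall velocity $f_\delta$, with bounds in $\cX$ independent of $\delta$.

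\emph{Step 1. Estimates away from $\Gamma$.} Consider $(h/\sqrt Q)_s-h_{\eta\eta}=F/\sqrt Q$ on $\T\times(0,R)$, with zero boundary values. By Lemma \ref{kato} and the Fredholm alternative, there is a unique solution. The same lemma and \eqref{Qbound} give $\int_\T|h|\,ds\le C$, uniformly in $\eta$, $R$ and $\delta$.

Let $R\to\infty$. Local parabolic estimates give a smooth solution on $\T\times[0,\infty)$ which is uniformly smooth outside any neighborhood of $\Gamma$. Since $h_s-\sqrt Q\,h_{\eta\eta}=F+Q_sh/(2Q)$, Lemma \ref{decay} shows that $h$ tends to a constant $h_\infty$. The difference decays rapidly with all its derivatives, uniformly in $\delta$. The smooth function
\begin{equation}\label{Phi}
\Phi=U\int_0^Y hU^{-2}\,dY'
\end{equation}
solves $\ell\Phi=F$, with $\Phi=\Phi_Y=0$ on the wall.

\emph{Step 2. Estimates near $\Gamma$.} Apply \eqref{crocco} to $\Psi+t\Phi$ and differentiate at $t=0$. The variation of $m$ is
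\begin{equation}\label{mdot}
\dot m=-\partial_y(m\Phi_Y)=-m^2\big(h_\eta-mU_{YY}h/U\big).
\end{equation}
It solves \eqref{model} in $\cO$, with $J=(m^{-2}\dot m)_y$, $F_1=-(mF)_y$ and $F_2=mF|_{y=0}$. By the second expression in \eqref{mdot}, $\dot m$ is uniformly smooth on compact subsets of $\cO\setminus\Gamma$.

Let $A=1+\zeta_0(m^{-2}-1)$. Let $\zeta_1$ be a cut-off function which equals $1$ near $\Gamma$ and is supported in $\{\zeta_0=1\}\cap\{y\le y_1\}$. Then $z=\zeta_1\dot m$ solves \eqref{model}, with $J=(Az)_y$ and new uniformly smooth data $F_1,F_2$. Multiplication by $z$ gives
\[
\|z_y\|\le C_0\big(\|z\|+\|F_1\|+\|F_2\|_{L^2(\T)}\big),
\]
where $C_0$ does not depend on $y_1$. Since $\|z\|\le y_1\|z_y\|$, a fixed small $y_1$ gives $\|z\|+\|z_y\|\le C$. By Lemma \ref{reg}(ii), $\dot m$ is uniformly smooth near $\Gamma$, and so is $\Phi_Y=-m^{-1}\int_0^y\dot m\,dy'$.

Near the other points of the wall we use \eqref{Phi}. Thus $\Phi$ is uniformly smooth in a strip along the wall. Integrating \eqref{h} from the top of this strip shows that $\Phi_Y-h_\infty/a_\delta$ is bounded in $\cS$.
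\end{proof}

Uniqueness will be needed in a class with no regularity in $s$.

\begin{pro}\label{unique}
Let $\Psi$ be the layer of Theorem \ref{thm1}, and let $\alpha\in\mathbb{R}$. Suppose that $\Phi_Y-\alpha$ and $\Phi_{YY}$ belong to $L^2(\T\times(0,\infty))$, that $\Phi=\Phi_Y=0$ at $Y=0$, and that $\partial_Y\ell\Phi=0$ in distributions. Then $\Phi=0$ and $\alpha=0$.
\end{pro}

\begin{proof}
There is $g\in L^2(\T)$ such that
\begin{equation}\label{pt}
|\Phi_Y|+|\Phi|/Y\le g(s)\min\{\sqrt Y,1\}.
\end{equation}
The distribution $\ell\Phi$ does not depend on $Y$. Apply it to the translates of a test function as they move to $Y=\infty$, writing $\Phi_{sY}=\partial_s(\Phi_Y-\alpha)$. Every term tends to zero, so $\ell\Phi=0$.

By \eqref{linvm} and interior regularity, $h$ is a smooth solution of $(h/\sqrt Q)_s=h_{\eta\eta}$ for $\eta>0$. By \eqref{pt} and \eqref{Ubound}, $|h|\le Cg(s)\min\{\eta^{1/4},1\}$. Lemma \ref{kato}, applied to $\pm h$, gives $h=0$. So $\Phi/U$ is independent of $Y$. It tends to zero at the wall, again by \eqref{pt} and \eqref{Ubound}. Hence $\Phi=0$, and then $\alpha=0$.
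\end{proof}

\section{Stream function formulation and approximate solutions}\label{sec-app}

From now on, $\Psi$ and $U$ are those of Theorem \ref{thm1}, $\e$ is small, constants do not depend on $\e$, and $\|\cdot\|$ is the norm of $L^2(D)$. The function $n$ is comparable to the distance from $\partial D$, and
\[
dx=ds\,dn,\qquad \Delta=\partial_n\big((1-2n)\partial_n\big)+(1-2n)^{-1}\partial_s^2 .
\]
Write $\Bu=(\partial_2\psi,-\partial_1\psi)=\psi_nx^\perp+r^{-2}\psi_sx$. Then $\curl\Bu=-\Delta\psi$ and $\Bu\cdot\nabla g=\{\psi,g\}:=\psi_ng_s-\psi_sg_n$. Since $D$ is simply connected, \eqref{NS} is equivalent to
\begin{equation}\label{stream}
\cN(\psi):=\{\psi,\Delta\psi\}-\e^2\Delta^2\psi=0,\qquad \psi=0,\ \ \psi_n=f\ \text{ on }\partial D.
\end{equation}

Fix a smooth function $\chi(n)$ with values in $[0,1]$, equal to $1$ for $n\le\frac18$ and to $0$ for $n\ge\frac14$. Every $\Phi\in\cX$ is uniquely of the form $\alpha Y+\beta-\beta(s,0)$ with $\beta\in\cS$. Let $H_\Phi$ be the harmonic function in $D$ with boundary values $\beta(s,0)$, and define
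\[
\cE\Phi=\alpha n-\e H_\Phi+\e\chi(n)\beta(s,n/\e).
\]
On $\partial D$ one has $\cE\Phi=0$ and $\partial_n\cE\Phi=\Phi_Y(s,0)-\e\,\partial_nH_\Phi$.

\begin{pro}\label{approx}
There are $\Phi_j\in\cX$, $j\ge0$, with $\Phi_0=\Psi$, which have the following property. Let $k_j=\partial_nH_{\Phi_{j-1}}|_{\partial D}$. For every $N\ge1$, the function
\[
\psi^N=\cE\Big(\sum_{j=0}^N\e^j\Phi_j+\e^{N+1}k_{N+1}Ye^{-Y}\Big)
\]
satisfies the boundary conditions in \eqref{stream}, and $|\cN(\psi^N)|\le C_N\e^N$ in $D$.
\end{pro}

\begin{proof}
Put $\Delta_\e=\partial_Y((1-2\e Y)\partial_Y)+\e^2(1-2\e Y)^{-1}\partial_s^2$. For $n\le\frac18$ one has $\cE\Phi=\e\tilde\Phi$, where $\tilde\Phi=\alpha Y-H_\Phi(s,\e Y)+\beta$, and
\[
\e\,\cN(\cE\Phi)=\tilde\Phi_Y\,\partial_s\Delta_\e\beta-\tilde\Phi_s\,\partial_Y\Delta_\e\beta-\Delta_\e^2\beta .
\]
Each term contains a rapidly decaying factor. Taylor's formula therefore gives
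\[
\e\,\cN(\cE\Phi)=\sum_{j=0}^N\e^j\cN_j(\Phi)(s,Y)+O(\e^{N+1}),
\]
uniformly for $\Phi$ in bounded subsets of $\cX$. Here each $\cN_j:\cX\to\cS$ is a continuous polynomial map of degree at most two, and $\cN_0=\partial_YP$. The expansion holds in all of $D$, since for $n\ge\frac18$ every term is smaller than any power of $\e$.

Insert the sum which defines $\psi^N$. The term of order zero vanishes by \eqref{Pr}. For $1\le j\le N$, the term of order $j$ is $\partial_Y\ell\Phi_j-F_j$, where $F_j\in\cS$ depends only on $\Phi_0,\dots,\Phi_{j-1}$. By Proposition \ref{solve} we can solve, successively,
\[
\ell\Phi_j=-\int_Y^\infty F_j\,dY',\qquad \partial_Y\Phi_j(s,0)=k_j .
\]
The harmonic function associated with $k_{N+1}Ye^{-Y}$ is zero. Hence the boundary values of $\partial_n\psi^N$ telescope to $f$.
\end{proof}

\section{Uniform estimate independent of the viscosity}\label{sec-uniform}

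Fix $N$. Let $\Bb$ be the velocity field of $\psi^N$, and let $T=\Bb\cdot\nabla$. In this section we estimate
\[
L\varphi=T\Delta\varphi+\{\varphi,\Delta\psi^N\}-\e^2\Delta^2\varphi,\qquad \varphi\in H^4(D)\cap H^2_0(D),
\]
in the norms
\[
\|\varphi\|_\e=\|\nabla\varphi\|+\e\|\Delta\varphi\|,\qquad \|g\|_*=\e\,\|(1+Y)^6g\|.
\]
We use Hardy's inequalities $\|v/n\|\le C\|\nabla v\|$ in $H^1_0$ and $\|v/n^2\|+\|\nabla v/n\|\le C\|\Delta v\|$ in $H_0^2$. In particular, $|\int gv|\le C\|g\|_*\|\nabla v\|$ for $v\in H_0^1$. The symbol $O_*$ denotes a quantity bounded by $C_j(1+Y)^{-j}$ for every $j$.

Define
\[
\rho=a+\chi(n)\big(U(s,Y)-a\big),\qquad \Theta=\varphi/\rho,\qquad Z=\rho\Delta\varphi-\varphi\Delta\rho=\dv(\rho^2\nabla\Theta).
\]
Then $c\min\{Y,1\}\le\rho\le C$ and $\nabla^j\partial_s^l(\rho-a)=\e^{-j}O_*$. The form of $\psi^N$ gives
\begin{equation}\label{b}
\Bb=\rho x^\perp+\Bb_1,\qquad |\Bb_1|\le C\e,\qquad \dv\Bb_1=-\rho_s .
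\end{equation}
Moreover, $\Delta\psi^N$ is constant for $n\ge\frac14$. For $n\le\frac14$ one has $\partial_s\Delta\psi^N=\e^{-1}O_*$ and $\partial_n\Delta\psi^N=\Delta\rho+\e^{-1}O_*$. Hence
\begin{align}
L\varphi&=T\Delta\varphi-\varphi_s\Delta\rho-\e^2\Delta^2\varphi+\e^{-1}O_*\cdot\nabla\varphi\label{L0}\\
&=\partial_sZ-\e^2\Delta^2\varphi+\dv(\Bb_1\Delta\varphi)+\cR,\label{L1}
\end{align}
where
\begin{equation}\label{R}
|\cR|\le O_*\big(|\Delta\varphi|+\e^{-1}|\nabla\varphi|+\e^{-2}|\varphi|\big).
\end{equation}
By Hardy's inequality, $\|\cR\|_*+\e\|Z\|\le C\|\varphi\|_\e$.

\subsection{Estimate near the wall}
The first lemma reduces everything to the weighted energy $\|\rho\nabla\Theta\|$.

\begin{lemma}\label{real}
One has $\Theta\in H_0^1(D)$, $\|\nabla\Theta\|\le C\|\varphi\|_\e$, and
\begin{gather}
\|\rho\nabla\Theta\|^2=-\int_DZ\Theta,\label{ray}\\
\|\varphi\|_\e\le C\big(\|\rho\nabla\Theta\|+\|L\varphi\|_*\big).\label{realest}
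\end{gather}
\end{lemma}

\begin{proof}
For $0<\delta\le1$ let $\rho_\delta=\rho+\delta$ and $\Theta_\delta=\varphi/\rho_\delta\in H^4\cap H_0^2$. Then
\[
|\nabla\Theta_\delta|\le C(1+\e/n)\big(|\nabla\varphi|+|\varphi|/n\big),
\]
and the right side has norm at most $C\|\varphi\|_\e$. So $\Theta_\delta\to\Theta$ in $H_0^1$ as $\delta\to0$. Since $Z_\delta:=\dv(\rho_\delta^2\nabla\Theta_\delta)=Z+\delta\Delta\varphi$, we obtain \eqref{ray}.

Put $V=\e\|\rho_\delta^{1/2}\nabla^2\Theta_\delta\|$ and $W=\|\nabla\Theta_\delta\|$. Note that $|\nabla\rho|+\e\rho^{-1/2}|\nabla^2\rho|\le C/n$. Differentiating $\varphi=\rho_\delta\Theta_\delta$ therefore gives
\begin{equation}\label{VW}
\|\varphi\|_\e\le C(V+W).
\end{equation}
Multiply \eqref{L1} by $\Theta_\delta$. Since $\nabla\Theta_\delta=0$ on $\partial D$, the viscous term is
\begin{align*}
\e^2\int\nabla^2(\rho_\delta\Theta_\delta):\nabla^2\Theta_\delta
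&=V^2-\e^2\int\Delta\rho\,|\nabla\Theta_\delta|^2+\e^2\int\Theta_\delta\nabla^2\rho:\nabla^2\Theta_\delta\\
&\ge V^2-CW(V+W).
\end{align*}
Since $\partial_s$ generates rotations, the convection term is
\[
\int\Theta_\delta\,\partial_sZ_\delta=\frac12\int\rho_\delta^2\,\partial_s|\nabla\Theta_\delta|^2=-\int\rho_\delta\rho_s|\nabla\Theta_\delta|^2=O(W^2).
\]
The remaining terms are bounded by $CW(\|\varphi\|_\e+\|L\varphi\|_*+\delta\|\varphi\|_{H^3})$. With \eqref{VW}, this gives
\[
V\le C\big(W+\|L\varphi\|_*+\delta\|\varphi\|_{H^3}\big).
\]
Apply \eqref{w2}, in the variable $Y$, to the components of $\nabla\Theta_\delta$. For $0<\theta\le\frac12$ it yields
\[
W\le C\sqrt\theta\,V+C\theta^{-1}\|\rho\nabla\Theta_\delta\|.
\]
Fix $\theta$ small, combine the last two inequalities with \eqref{VW}, and let $\delta\to0$.
\end{proof}

\subsection{Estimate in the core}
Let $D_0=\{n>\frac14\}$. The next lemma is a linear, quantitative form of the Prandtl--Batchelor principle.

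\begin{lemma}\label{core}
If $\int_{D_0}\Delta\varphi=0$, then $\e\|(1+Y^2)Z\|\le C(\|\varphi\|_\e+\|L\varphi\|_*)$.
\end{lemma}

\begin{proof}
For $Y\ge1$ put $\kappa=\Delta\rho/\rho$ and $G=Z/\rho=\Delta\varphi-\kappa\varphi$. By \eqref{b},
\[
T(\kappa\varphi)=\varphi_s\Delta\rho+\kappa\,\Bb_1\cdot\nabla\varphi+\varphi\,T\kappa,\qquad |\kappa|+|T\kappa|=\e^{-2}O_* .
\]
Hence \eqref{L0} shows that
\begin{equation}\label{G}
TG-\e^2\Delta G=g\quad\text{for } Y\ge1,
\end{equation}
where $g-L\varphi$ obeys the bound \eqref{R}. Thus
\[
S:=\|Z\|+\|(1+Y)^6g\|_{L^2(Y\ge1)}\le C\e^{-1}\big(\|\varphi\|_\e+\|L\varphi\|_*\big),
\]
and it suffices to prove $\|Y^2G\|_{L^2(Y\ge1)}\le CS$.

\emph{Step 1. Streamline coordinates.} We have $|\psi^N-an|\le C\e$ in $D$, and $c\le\psi^N_n\le C$ for $\e\le n\le\frac14$. Put $t=\psi^N/\e-t_0$, where the constant $t_0$ is so large that $t\le0$ for $Y\le1$. Let $\Lambda=a/(8\e)$. The annulus $\mathcal{A}=\{0<t<\Lambda\}$ lies in $\{\e<n<\frac14\}$, and $(s,t)$ are coordinates on it. In these coordinates,
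\[
dx=\frac{\e\,ds\,dt}{\psi^N_n},\qquad T=\psi_n^N\partial_s,\qquad c|v_t|\le\e|\nabla v|\le C(|v_t|+\e|v_s|).
\]
Let $\bar G(t)$ be the mean of $G$ in $s$, and let $\tilde G=G-\bar G$. Define the weights $w=\min\{t_+,\Lambda/2\}$ on $D$ and $w_1=\min\{t,\Lambda-t\}$ on $\mathcal{A}$. Put
\[
E=\e\|w^3\nabla G\|,\qquad I_j=\|w_1^j\tilde G\|_{L^2(\mathcal{A})}.
\]

\emph{Step 2. The viscous energy.} Multiply \eqref{G} by
\[
\xi=w^6G-\sigma(t),\qquad \sigma(t)=\int_0^t(w^6)'\,\bar G\,dt' .
\]
This function vanishes for $t\le0$. The convection term integrates to zero, because $Tt=0$ and $\dv\Bb=0$. Also $\nabla\xi=w^6\nabla G+(w^6)'\tilde G\nabla t$, and $w=w_1$ wherever $(w^6)'\ne0$.

For $t>0$ one has $|\sigma|/w^6\le6w^{-1}\int_0^w|\bar G|\,dt'$. On $t<\Lambda/2$, the norm of this function is at most $CS$ by Hardy's inequality for averages. On $t\ge\Lambda/2$ it is a constant bounded by $C\|G\|_{L^1(\mathcal{A})}\le CS$. Hence $|\int g\xi|\le CS^2$, and
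\begin{equation}\label{E}
E^2\le CEI_2+CS^2 .
\end{equation}

\emph{Step 3. Oscillation along streamlines.} Let $G^\sharp$ be the primitive of $\tilde G$ in $s$ with zero mean. Multiply \eqref{G} by $w_1^6G^\sharp$, extended by zero outside $\mathcal{A}$. The convection term equals $-\e\iint w_1^6\tilde G^2\,ds\,dt$. On each streamline, the $L^2$ norms of $G^\sharp$ and $G^\sharp_t$ are bounded by those of $\tilde G$ and $G_t$, respectively. Since $w_1\le w$, $|w_1'|\le1$ and $\e w_1\le C$, we obtain
\begin{equation}\label{I3}
I_3^2\le CE(E+I_2)+CS^2 .
\end{equation}
By H\"older's inequality, $I_2\le I_3^{2/3}I_0^{1/3}\le CI_3^{2/3}S^{1/3}$. So \eqref{E} and \eqref{I3} give $I_3+E\le CS$.

\emph{Step 4. Conclusion.} There is a constant $Y_2\ge1$ such that $w\ge cY$ for $Y\ge Y_2$. Hence $\|n^3\nabla G\|_{L^2(Y\ge Y_2)}\le C\e^2S$. On $D_0$ the function $G=\Delta\varphi$ has zero mean, so $\|G\|_{H^1(D_0)}\le C\e^2S$. Integration by parts in $n$ gives
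\[
\int_{\e Y_2}^{1/4}n^4G^2\,dn\le C\,G(s,\tfrac14)^2+C\int_{\e Y_2}^{1/4}n^6G_n^2\,dn .
\]
By the trace theorem, $\|n^2G\|_{L^2(Y\ge Y_2)}\le C\e^2S$. On $1\le Y\le Y_2$ the required bound is immediate.
\end{proof}

\subsection{Estimate for high frequencies}
Let $\Pi_K$ be the projection onto the angular modes $e^{iks}$ with $|k|\le K$. On the other modes we test the equation with $\hat\Theta_k/(ik)$, suitably cut off. This plays the role of the imaginary part of the energy identity in \cite{WX}.

\begin{pro}\label{high}
There are $K$, $C$ and $\zeta\in C_c^\infty(0,\infty)$, independent of $\e$, such that
\[
\|\varphi\|_\e\le C\|L\varphi\|_*+C\e^{-1}\big\|\Pi_K\big(\zeta(Y)\Theta\big)\big\|\qquad\text{whenever }\int_{D_0}\Delta\varphi=0 .
\]
\end{pro}

\begin{proof}
Put $X=\|\varphi\|_\e+\|L\varphi\|_*$. For $\lambda>1$, choose $\zeta$ with $0\le\zeta\le1$ and $\zeta=1$ on $[1/\lambda,\lambda]$. In \eqref{ray} we write
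\[
\Theta=(1-\zeta)\Theta+\partial_s\Xi+\Pi_K(\zeta\Theta),\qquad \Xi=\partial_s^{-1}(1-\Pi_K)(\zeta\Theta).
\]
Since $(1-\zeta)Y\le\lambda^{-1}(1+Y^2)$, Lemmas \ref{real} and \ref{core} give
\[
\Big|\int(1-\zeta)Z\Theta\Big|\le\lambda^{-1}\e\|(1+Y^2)Z\|\,\|\Theta/n\|\le C\lambda^{-1}X^2 .
\]
The angular modes are orthogonal for both $\|\nabla\cdot\|$ and $\|\Delta\cdot\|$, and $\rho$ is bounded below on the support of $\zeta$. Thus $\|\Xi\|_\e\le K^{-1}\|\zeta\Theta\|_\e\le C_\lambda K^{-1}X$. Multiplying \eqref{L1} by $\Xi$, we find
\[
\Big|\int Z\,\partial_s\Xi\Big|\le CX\|\Xi\|_\e\le C_\lambda K^{-1}X^2 .
\]
The last part contributes at most $C\e^{-1}X\|\Pi_K(\zeta\Theta)\|$. By \eqref{ray} and \eqref{realest},
\[
X^2\le(C\lambda^{-1}+C_\lambda K^{-1})X^2+C\e^{-1}X\|\Pi_K(\zeta\Theta)\|+C\|L\varphi\|_*^2 .
\]
Choose first $\lambda$ and then $K$ large.
\end{proof}

\subsection{Estimate for low frequencies}
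A change of the vorticity in the core is represented by $\varphi_*=n(1-\chi e^{-Y})\in H^4\cap H_0^2$. It satisfies $\Delta\varphi_*=-2$ on $D_0$ and $\|\varphi_*\|_\e\le C$. By \eqref{b} and \eqref{L0}, $L\varphi_*=\e^{-1}O_*$, so that
\begin{equation}\label{star}
\|L\varphi_*\|_*\le C\e^{1/2}.
\end{equation}
Every $\varphi$ has a unique decomposition $\varphi=\alpha\varphi_*+\varphi_1$ with $\alpha\in\mathbb{R}$ and $\int_{D_0}\Delta\varphi_1=0$.

\begin{pro}\label{linear}
For all sufficiently small $\e$,
\begin{equation}\label{uniform}
\e^{1/2}|\alpha|+\|\varphi_1\|_\e\le C\|L\varphi\|_* .
\end{equation}
Consequently $L:H^4\cap H^2_0\to L^2$ is invertible, and $\|L^{-1}\|\le C\e^{-12}$.
\end{pro}

\begin{proof}
Suppose that \eqref{uniform} fails. Then there are a sequence $\e\to0$ and functions $\varphi$ such that
\begin{equation}\label{contra}
|\alpha|+\e^{-1/2}\|\varphi_1\|_\e=1,\qquad \e^{-1/2}\|L\varphi\|_*\to0 .
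\end{equation}
For $n<\frac18$ write $\varphi=\e\Phi^\e(s,Y)$ and $\varphi_1=\e\Phi_1^\e(s,Y)$, so that $\Phi^\e=\alpha Y(1-e^{-Y})+\Phi_1^\e$. By \eqref{contra}, $\partial_Y\Phi_1^\e$ and $\partial_Y^2\Phi_1^\e$ are bounded in $L^2(ds\,dY)$. Along a subsequence, $\alpha\to\alpha_0$ and $\Phi^\e\rightharpoonup\Phi$ in $L^2(\T;H^2(0,R))$ for every $R$. The limit satisfies $\Phi=\Phi_Y=0$ at $Y=0$, and $\Phi_Y-\alpha_0,\ \Phi_{YY}\in L^2$.

In the variables $(s,Y)$, the map $\Phi^\e\mapsto\e L\varphi$ is a differential operator whose coefficients converge in $C^\infty_{\rm loc}$ to those of $\partial_Y\ell$. By \eqref{contra}, $\e L\varphi\to0$ in $L^2(ds\,dY)$. Hence $\partial_Y\ell\Phi=0$, and Proposition \ref{unique} gives $\alpha_0=0$ and $\Phi=0$.

Each Fourier coefficient of $\zeta\Phi_1^\e/U$ is now bounded in $H^1$, has fixed compact support, and tends weakly to zero. By Rellich's theorem,
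\[
\e^{-3/2}\|\Pi_K(\zeta\varphi_1/\rho)\|=\|\Pi_K(\zeta\Phi_1^\e/U)\|_{L^2(ds\,dY)}\to0 .
\]
Also $\e^{-1/2}\|L\varphi_1\|_*\to0$, by \eqref{star} and \eqref{contra}. Proposition \ref{high} gives $\e^{-1/2}\|\varphi_1\|_\e\to0$. This contradicts \eqref{contra} and proves \eqref{uniform}.

It follows that $\|\nabla\varphi\|\le C\e^{-1/2}\|L\varphi\|_*\le C\e^{-6}\|L\varphi\|$. Elliptic regularity for the clamped bilaplacian gives
\[
\e^2\|\varphi\|_{H^4}\le C\big(\|L\varphi\|+\|\varphi\|_{H^3}+\e^{-2}\|\nabla\varphi\|\big).
\]
Since $\|\varphi\|_{H^3}\le C\|\varphi\|_{H^4}^{2/3}\|\nabla\varphi\|^{1/3}$, we obtain
\[
\|\varphi\|_{H^4}\le C\e^{-2}\|L\varphi\|+C\e^{-6}\|\nabla\varphi\|\le C\e^{-12}\|L\varphi\|.
\]
Finally, $L$ is a compact perturbation of the isomorphism $-\e^2\Delta^2$. Being injective, it is onto.
\end{proof}

\section{Existence of Prandtl--Batchelor flows}\label{sec-nonlin}

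\begin{proof}[Proof of Theorem \ref{thm2}]
Let $N\ge26$. For $\varphi\in H^4\cap H_0^2$, the function $\psi=\psi^N+\varphi$ solves \eqref{stream} if and only if
\[
\varphi=-L^{-1}\big(\cN(\psi^N)+\{\varphi,\Delta\varphi\}\big).
\]
One has $\|\{\varphi,\Delta\tilde\varphi\}\|\le C\|\varphi\|_{H^4}\|\tilde\varphi\|_{H^4}$. By Propositions \ref{approx} and \ref{linear}, on the ball $\|\varphi\|_{H^4}\le\e^{13}$ the right side has norm at most $C\e^{14}$ and Lipschitz constant at most $C\e$. For small $\e$ there is therefore a unique fixed point in this ball, and
\begin{equation}\label{err}
\|\psi-\psi^N\|_{C^2(\overline D)}\le C\|\psi-\psi^N\|_{H^4}\le C_N\e^{N-12}.
\end{equation}
The solution is smooth by elliptic regularity.

Let $\Bu^\nu$ be the velocity field obtained for $N=26$. For $N>26$ one has $\|\psi^N-\psi^{26}\|_{H^4}\le C_N\e^{24}$. By uniqueness in the ball, the solution obtained for $N$ coincides with that for $26$ when $\e$ is small. Hence \eqref{err} holds for this one solution and every $N\ge26$.

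The estimate \eqref{main} follows from \eqref{b} and \eqref{err}. On compact subsets of $D$, the function $-\Delta\psi^N$ differs from a constant $2a+O(\e)$ by less than any power of $\e$. This gives (2), with $2a_\nu=\curl\Bu^\nu(0)$.

On $n\le\frac14$, the function $\psi_n-U$ is $O(\e)$, has a bounded derivative in $n$, and vanishes on the wall. This gives (3). It also gives $|\psi_n-U|\le C\e\min\{Y,1\}$, so that $\psi_n>0$ for $0<n\le\frac14$ by \eqref{Ubound}. On the disk $n\ge\frac18$ one has $\psi=an+O(\e)$ in $C^2$, so $\psi$ is strictly concave there. Hence the maximum point of $\psi$ is its only critical point in the open disk. Every other level curve in $D$ is compact and regular, and it encloses this point. This proves (1).
\end{proof}

\appendix
\section{Some elementary lemmas}

The first lemma is a consequence of Kato's inequality. It requires no bound on $\gamma$.

\begin{lemma}\label{kato}
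Let $0<R\le\infty$. Let $\gamma>0$ and $z$ be smooth on $\T\times(0,R)$, with $(\gamma z)_s-z_{\eta\eta}\le F$. Suppose that $I(\eta)=\int_\T z_+\,ds$ is bounded, that $I(0+)=0$, and that $I(R-)=0$ if $R<\infty$. Then
\[
\sup I\le\int_0^R\!\!\int_\T\eta\,F_+\,ds\,d\eta .
\]
In particular, $z\le0$ if $F=0$.
\end{lemma}

\begin{proof}
We may assume that the right side is finite. One has $(z_+)_{\eta\eta}\ge1_{\{z>0\}}z_{\eta\eta}$ in distributions, and $1_{\{z>0\}}(\gamma z)_s=(\gamma z_+)_s$ almost everywhere. Integration over $\T$ gives $-I''\le g:=\int_\T F_+\,ds$. So the function $I(\eta)-\int_0^R\min\{\eta,\eta'\}g(\eta')\,d\eta'$ is convex, bounded above, and nonpositive at the finite endpoints. It is therefore nonpositive.
\end{proof}

\begin{lemma}\label{decay}
Let $c\le A\le C$, and let $h$ be a bounded smooth solution of $h_s-Ah_{\eta\eta}=F$ on $\T\times[\eta_0,\infty)$.
\begin{enumerate}
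\item[(i)] If $F\le0$, then $h\le\max h(\cdot,\eta_0)$. If $F\ge0$, then $h\ge\min h(\cdot,\eta_0)$.
\item[(ii)] Suppose that $F$ decays faster than any power and that all derivatives of $h$ are bounded. Then, for some constant $h_\infty$, the function $h-h_\infty$ and all its derivatives decay faster than any power. The constants depend only on the assumed bounds.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $F\le0$ and $\theta>0$. The subsolution $h-\theta\eta$ attains its maximum. By the strong maximum principle and periodicity, it does so at $\eta=\eta_0$. Let $\theta\to0$. For $F\ge0$, consider $-h$.

(ii) Fix $j\ge1$, let $R$ be large, and let $o(R)$ be the oscillation of $h$ on $\eta\ge R$. Applying (i) to $\pm h-C(R^{-j}-\eta^{-j})$ gives
\[
o(R)\le\operatorname{osc}h(\cdot,R)+CR^{-j}.
\]
Let $v=h-\inf_{\eta\ge R}h$. Harnack's inequality and periodicity give
\[
\max v(\cdot,R+1)\le C\big(\min v(\cdot,R+1)+R^{-j}\big).
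\]
Hence $o(R+1)\le\theta\,o(R)+CR^{-j}$ for some $\theta<1$, and so $o(R)\le CR^{-j}$. The decay of the derivatives follows by interpolation.
\end{proof}

The first inequality below is of the kind used in \cite{GHM,WX}.

\begin{lemma}
For $v\in H^1(0,\infty)$ and $\theta>0$,
\begin{gather}
\int_0^\infty v^2\le C\Big(\int_0^\infty yv^2\Big)^{2/3}\Big(\int_0^\infty v_y^2\Big)^{1/3},\label{w1}\\
\int_0^\theta v^2\le C\theta\int_0^{2\theta}y\,v_y^2+C\int_\theta^{2\theta}v^2 .\label{w2}
\end{gather}
Both inequalities remain true when every integral includes an integration in $s$.
\end{lemma}

\begin{proof}
Since $\sup v^2\le2\|v\|\|v_y\|$, one has $\|v\|^2\le2\theta\|v\|\|v_y\|+\theta^{-1}\int yv^2$. Hence $\|v\|^2\le4\theta^2\|v_y\|^2+2\theta^{-1}\int yv^2$. Optimizing in $\theta$, after integrating in $s$ if necessary, gives \eqref{w1}.

Let $\tilde v=v\min\{1,(2-y/\theta)_+\}$. From $\int\tilde v^2=-2\int y\tilde v\tilde v_y$ we get $\|\tilde v\|\le2\|y\tilde v_y\|$, which implies \eqref{w2}.
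\end{proof}

\begin{thebibliography}{99}

\bibitem{Batchelor} G. K. Batchelor, On steady laminar flow with closed streamlines at large Reynolds number, \emph{J. Fluid Mech.} 1 (1956), 177--190.

\bibitem{Burggraf} O. R. Burggraf, Analytical and numerical studies of the structure of steady separated flows, \emph{J. Fluid Mech.} 24 (1966), 113--151.

\bibitem{DM} E. Dormy and H. K. Moffatt, Prandtl--Batchelor flow in a cylindrical domain, \emph{SIAM J. Appl. Math.} 84 (2024), 1658--1667.

\bibitem{DIN} T. D. Drivas, S. Iyer and T. T. Nguyen, The Feynman--Lagerstrom criterion for boundary layers, \emph{Arch. Ration. Mech. Anal.} 248 (2024); arXiv:2308.15447.

\bibitem{FGLT} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on a disk, \emph{Comm. Math. Phys.} 397 (2023); arXiv:2111.03996.

\bibitem{FGLT2} M. Fei, C. Gao, Z. Lin and T. Tao, Prandtl--Batchelor flows on an annulus, arXiv:2111.07114.

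\bibitem{FPZ} M. Fei, X. Pan and J. Zhao, Vanishing viscosity limit of the Navier--Stokes equations in a horizontally periodic strip, arXiv:2312.14376.

\bibitem{FL} R. P. Feynman and P. A. Lagerstrom, Remarks on high Reynolds number flows in finite domains, \emph{Proc. IX International Congress on Applied Mechanics}, vol. 3, 1956, 342--343.

\bibitem{GHM} I. Gallagher, M. Higaki and Y. Maekawa, On stationary two-dimensional flows around a fast rotating disk, \emph{Math. Nachr.} 292 (2019), 273--308.

\bibitem{GZ} C. Gao and L. Zhang, On the steady Prandtl boundary layer expansions, \emph{Sci. China Math.} 66 (2023).

\bibitem{GM} D. G\'erard-Varet and Y. Maekawa, Sobolev stability of Prandtl expansions for the steady Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 233 (2019), 1319--1382.

\bibitem{GXX} C. Gui, C. Xie and H. Xu, A selection principle for 2D steady Euler flows via the vanishing viscosity limit, arXiv:2601.08647.

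\bibitem{GI2} Y. Guo and S. Iyer, Regularity and expansion for steady Prandtl equations, \emph{Comm. Math. Phys.} 382 (2021).

\bibitem{GI} Y. Guo and S. Iyer, Validity of steady Prandtl layer expansions, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{Hess} P. Hess, \emph{Periodic-Parabolic Boundary Value Problems and Positivity}, Longman, 1991.

\bibitem{IM} S. Iyer and N. Masmoudi, Global-in-$x$ stability of steady Prandtl expansions for 2D Navier--Stokes flows, preprint, 2020.

\bibitem{JT} Z. Jia and T. Tao, Prandtl Batchelor flow in a periodic channel with counter moving walls, arXiv:2611.34443.

\bibitem{Kim} S.-C. Kim, On Prandtl--Batchelor theory of a cylindrical eddy: existence and uniqueness, \emph{Z. Angew. Math. Phys.} 51 (2000), 674--686.

\bibitem{Lieberman} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem{OS} O. A. Oleinik and V. N. Samokhin, \emph{Mathematical Models in Boundary Layer Theory}, Chapman \& Hall/CRC, 1999.

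\bibitem{PZZ} X. Pan, C. Zhao and J. Zhao, Vanishing viscosity limit of the stationary Navier--Stokes equations in an expanding annulus, arXiv:2610.17754.

\bibitem{Prandtl} L. Prandtl, \"Uber Fl\"ussigkeitsbewegung bei sehr kleiner Reibung, \emph{Verh. III. Intern. Math. Kongr., Heidelberg 1904}, Teubner, 1905, 484--491.

\bibitem{Squire} H. B. Squire, Note on the motion inside a region of recirculation (cavity flow), \emph{J. Roy. Aero. Soc.} 60 (1956), 203--205.

\bibitem{WX} Y. Wang and C. Xie, Uniform structural stability of Hagen--Poiseuille flows in a pipe, arXiv:1911.00749.

\bibitem{WZ} Y. Wang and Z. Zhang, Global $C^\infty$ regularity of the steady Prandtl equation with favorable pressure gradient, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 38 (2021).

\bibitem{Wood} W. W. Wood, Boundary layers whose streamlines are closed, \emph{J. Fluid Mech.} 2 (1957), 77--87.

\end{thebibliography}

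\end{document}
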